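\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}

\title{When Gr\"unbaum meets Szemer\'edi and Trotter\\
{\Large -- How Movable Can an $(n_k)$ Configuration Be? --}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $(n_k)$ configuration consists of $n$ points and $n$ lines, each incident with $k$ elements of the other kind. For $k\geq4$ the incidence equations overdetermine such a figure, and yet many of them can be deformed. We ask how many degrees of freedom they can have.

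We prove that there are at most $144\,n/k^3$. This holds for all $n$ and all $k\geq3$, over the real and the complex numbers, and for infinitesimal as well as finite motions. The best earlier bound known to us has order $n/k^2$. If additional incidences are allowed, the order $n/k^3$ is attained by connected real configurations for every $n\geq4k^3$.

Since every configuration has eight projective motions, the bound contains the Szemer\'edi--Trotter theorem. The same method limits the dimension that a spatial configuration can span. The main step is a version of Pieri's rule for finite configurations.
\end{abstract}

\tableofcontents

\parskip=2mm
\section{Introduction}

\rightline{\small\it Eppur si muove.}
\rightline{\small Attributed to Galileo}
\medskip

A figure with more incidences than coordinates is not expected to move. Berman, G\'evay, Richter-Gebert and Tabachnikov \cite{BGRT} found that the classical $(21_4)$ configuration of Gr\"unbaum and Rigby \cite{GR} moves nonetheless, and that all trivial celestial configurations do the same. The cause is Poncelet's Porism, which makes some of the incidence conditions redundant.

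Their discovery shows that counting equations cannot tell us how movable a configuration is, because any incidence theorem hidden in the figure spoils the count. So how much freedom can all incidence theorems together produce? In this article we give a bound that holds for every configuration, and we show that in the presence of additional incidences it is best possible up to an absolute constant. The proof is self-contained and uses little more than linear algebra.

\subsection{Configurations and their degrees of freedom}

An \emph{$(n_k)$ configuration} has $n$ distinct points and $n$ distinct lines, with exactly $k$ points on each line and exactly $k$ lines through each point. The standard reference is Gr\"unbaum's book \cite{Gr}. Following \cite{BGRT}, we speak of a \emph{pre-$(n_k)$ configuration} if ``exactly'' is relaxed to ``at least''. It is \emph{connected} if its incidence graph is.

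The number of \emph{degrees of freedom} is the dimension of the space of nearby figures in which all incidences persist. We include the eight projective motions in this number. So a configuration is movable if it has more than eight degrees of freedom, and the Poncelet motions give the Gr\"unbaum--Rigby configuration ten. Earlier movable examples are due to Berman \cite{Be06,Be08}, and the corresponding infinitesimal theory is developed in \cite{BLS}. The naive count, $4n$ coordinates minus $kn$ equations, gives at most zero in all these cases.

\subsection{The Szemer\'edi--Trotter theorem}

There is one general restriction on highly incident figures that no incidence theorem can overcome.

\noindent
{\bf Szemer\'edi--Trotter Theorem \cite{ST}:} {\it Between $n$ points and $n$ lines in the real plane there are $O(n^{4/3})$ incidences.}

T\'oth \cite{To} and Zahl \cite{Za} extended this to the complex plane, and Lewko \cite{Le} has recently found a version for arbitrary fields. For us the theorem says that a pre-$(n_k)$ configuration needs $n\geq ck^3$, for an absolute constant $c>0$.

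Arrangements within a constant factor of this bound are very special. Currier, Solymosi and Yu \cite{CSY} showed that a positive fraction of their points has a bounded number of degrees of freedom, and a description of their arithmetic structure is announced in \cite{SoTi}. These results concern a part of the arrangement, and only the range $n=O(k^3)$.

\subsection{The limit of movability}

For whole configurations of arbitrary size, the best earlier result that we know is due to Dvir, Garg, Oliveira and Solymosi \cite[Theorem 4.1]{DGOS}. Applied to all collinear triples of an $(n_k)$ configuration, it allows at most $16n/(k^2-k+8)$ degrees of freedom. We gain a further factor of order $k$.

\begin{maintheorem}
Let $k\geq3$.
\begin{itemize}
\item[(i)] Every pre-$(n_k)$ configuration in the real or complex projective plane, and in particular every $(n_k)$ configuration, has at most
\[
144\,\frac{n}{k^3}
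\]
degrees of freedom. The same number bounds the dimension of its space of infinitesimal motions.
\item[(ii)] For every $n\geq4k^3$ there is a connected real pre-$(n_k)$ configuration with more than $n/(4k^3)$ degrees of freedom.
\end{itemize}
\end{maintheorem}

The Szemer\'edi--Trotter theorem says that the first eight degrees of freedom cost on the order of $k^3$ points. The Main Theorem says that all further ones cost as much. We also prove a sharp version in which points and lines have different numbers of incidences.

One qualification is needed. The examples in (ii) have additional incidences. For arbitrarily large $n$ we can arrange that exactly $k$ incidences per element are prescribed (Section~\ref{sec:exact}), but we do not know whether the order $n/k^3$ can be reached with no other incidences present.

\subsection{Overview of the paper}

Section~\ref{sec:prelim} encodes an infinitesimal motion as a function on the incidences that is linear along each line and along each pencil. It also introduces such functions of higher degree. Section~\ref{sec:main} proves part (i) from two estimates. The first, which is the new ingredient, says that $D$ independent motions force about $Dk^2$ independent functions of degree about $k/2$. The second adapts the design matrix method and says that there are only $O(n/k)$ such functions. Section~\ref{sec:examples} proves part (ii) and discusses further examples. A known lemma from linear algebra is proved in the appendix.

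\section{Preliminaries on flags and forms}\label{sec:prelim}

\subsection{Real and complex realisations}

It costs nothing to work with a more general object than a configuration.

\begin{definition}
Let $r,k\geq3$. An \emph{$[r,k]$-system} consists of $n\geq1$ distinct points of $\mathbb{CP}^2$, finitely many distinct lines, and a set of incident pairs $(p,\ell)$, called \emph{flags}. Each point must belong to at least $r$ flags, and each line to at least $k$ flags.
\end{definition}

The flags are the incidences that we want to preserve, and there may be others. A pre-$(n_k)$ configuration with all its incidences is a $[k,k]$-system.

We fix a coordinate vector in $\C^3$ for each point and each line, and denote it by the same letter. We write $\langle v,w\rangle=\sum v_iw_i$, without complex conjugation, and $v^\perp=\{w:\langle v,w\rangle=0\}$. The points of a line $\ell$ are pairwise non-proportional vectors in the two-dimensional space $\ell^\perp$. The same holds for the lines through a point $p$, in the space $p^\perp$.

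The \emph{realisation space} of a system consists of all placements of its elements as distinct points and distinct lines for which every flag is incident. Its dimension at the given placement is the number of degrees of freedom. An \emph{infinitesimal motion} assigns velocities $\dot p\in\C^3/\C p$ and $\dot\ell\in\C^3/\C\ell$ such that
\begin{equation}\label{eq:flex}
\langle\ell,\dot p\rangle+\langle\dot\ell,p\rangle=0\qquad\text{for every flag }(p,\ell).
\end{equation}
The solutions of (\ref{eq:flex}) include the Zariski tangent space of the realisation space, so their dimension bounds the number of degrees of freedom. The real points of a variety have real dimension at most its complex dimension. For upper bounds it is therefore enough to study (\ref{eq:flex}) over $\C$.

Every system has at least eight degrees of freedom. Indeed, it contains four points in general position: take two of its lines through a common point, and two further points on each.

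\subsection{Forms on a configuration}

A \emph{form} is a homogeneous polynomial, possibly zero.

\begin{definition}
For $i,j\geq0$, let $H(i,j)$ be the vector space of complex functions $f$ on the flags with the following property. For each line $\ell$ there is a form $f_\ell$ of degree $i$ on $\ell^\perp$, and for each point $p$ there is a form $f_p$ of degree $j$ on $p^\perp$, such that
\[
f(p,\ell)=f_\ell(p)=f_p(\ell)\qquad\text{for every flag }(p,\ell).
\]
We put $H(i,-1)=0$ and $h(i,j)=\dim H(i,j)$.
\end{definition}

A non-zero binary form of degree $i$ has at most $i$ non-proportional zeros. So for $i<k$ and $j<r$ the forms $f_\ell$ and $f_p$ are determined by $f$, and they depend linearly on it.

\begin{lemma}\label{lem:flex}
The space of infinitesimal motions is isomorphic to $H(1,1)$.
\end{lemma}

\begin{proof}
The space $\C^3/\C p$ is dual to $p^\perp$. Hence a velocity $\dot p$ is the same thing as a linear form $f_p=\langle\,\cdot\,,\dot p\rangle$ on $p^\perp$. Likewise, $\dot\ell$ is the same thing as a linear form $f_\ell=-\langle\dot\ell,\,\cdot\,\rangle$ on $\ell^\perp$. Equation (\ref{eq:flex}) now reads $f_p(\ell)=f_\ell(p)$.
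\end{proof}

\subsection{Balanced subspaces}

A family of subspaces that is not concentrated anywhere can be spread out evenly by a change of metric.

\begin{lemma}\label{lem:balance}
Let $(U_p)$ be a finite family of subspaces of a finite-dimensional complex vector space $E\neq0$, and put $\kappa=\sum_p\dim U_p/\dim E$. Suppose that
\[
\sum_p\dim\big((U_p+E')/E'\big)>\kappa\dim(E/E')
\]
for every subspace $E'$ other than $0$ and $E$. Then $E$ has a Hermitian inner product for which the orthogonal projections $\Pi_p$ onto $U_p$ satisfy $\sum_p\Pi_p=\kappa\cdot\mathrm{id}$.
\end{lemma}

This is known. For one-dimensional subspaces it goes back to Barthe \cite{Ba} and Forster \cite{Fo}, and versions for general subspaces appear in \cite{BCCT,DH}. Appendix~\ref{app} proves the form stated here.

\section{From forms to motions}\label{sec:main}

\subsection{Counting motions}

Throughout this section we fix an $[r,k]$-system with $n$ points. Our first theorem says that many forms of low degree force many forms of high degree.

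\begin{theoremA}
Let $d\geq1$ and $j\geq0$ satisfy $k\geq d+2$ and $r\geq d+j+1$. Then
\[
\binom{d+2}{2}h(1,j)\ \leq\ h(d+1,j)+h(d-1,j+1)+\binom{d+1}{2}h(1,j-1).
\]
\end{theoremA}

The second theorem limits the number of forms of any degree.

\begin{theoremB}
For $0\leq i<k$ and $0\leq j<r$ we have
\[
h(i,j)\ \leq\ \frac{(j+1)\,n}{1+\dfrac{r}{j+1}\Big(\dfrac{k}{i+1}-1\Big)}.
\]
\end{theoremB}

With $\gamma(x)=x/(k-x)$ this gives, for $i+1<k$,
\begin{equation}\label{eq:simple}
h(i,j)\ \leq\ (j+1)^2\,\gamma(i+1)\,\frac nr .
\end{equation}
For $i=j=1$ we only recover the order of magnitude of \cite{DGOS}. However, up to $i\approx k/2$ the bound (\ref{eq:simple}) grows linearly with the degree, while Theorem A forces quadratic growth. We exploit this difference first, and prove Theorems A and B afterwards.

\begin{theoremC}
If $r\geq k\geq3$, then
\[
h(1,1)\leq144\,\frac{n}{rk^2}\qquad\text{and}\qquad h(1,0)\leq40\,\frac{n}{rk^2}.
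\]
\end{theoremC}

\begin{proof}
For $k=3,4,5$ we have $\gamma(2)\leq20/k^2$, and (\ref{eq:simple}) suffices. So let $k\geq6$ and put $m=\lfloor k/2\rfloor\geq3$. We apply Theorem A with $(d,j)=(m-1,1)$, and estimate its last term by Theorem A with $(d,j)=(m-2,0)$. Together with (\ref{eq:simple}) this gives
\begin{align*}
\binom{m+1}{2}h(1,1)&\leq h(m,1)+h(m-2,2)+h(m-1,0)+h(m-3,1)\\
&\leq\big(4\gamma(m+1)+9\gamma(m-1)+\gamma(m)+4\gamma(m-2)\big)\frac nr .
\end{align*}
Similarly, the case $(d,j)=(m-1,0)$ gives
\[
\binom{m+1}{2}h(1,0)\leq h(m,0)+h(m-2,1)\leq\big(\gamma(m+1)+4\gamma(m-1)\big)\frac nr .
\]
Put $\varepsilon=4/(k+2)$. Since $\gamma$ is increasing, $m\leq k/2$ and $k\geq6$, we have
\[
\gamma(m+1)\leq\frac{k+2}{k-2}\leq1+2\varepsilon,\qquad\gamma(m)\leq1,\qquad\gamma(m-2)\leq\gamma(m-1)\leq1-\varepsilon .
\]
So the first bracket is at most $18-5\varepsilon\leq18(1-k^{-2})$, and the second is at most $5-2\varepsilon\leq5(1-k^{-2})$. It remains to divide by $\binom{m+1}{2}\geq k^2(1-k^{-2})/8$.
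\end{proof}

By Lemma~\ref{lem:flex}, the case $r=k$ is part (i) of the Main Theorem. A system with $I$ flags has $n\leq I/r$, and duality preserves motions. Hence \emph{every $[r,k]$-system has at most $144\,I/(rk)^2$ degrees of freedom}, whichever of $r$ and $k$ is larger.

\subsection{Proof of Theorem A}

Let $S_d$ be the space of forms of degree $d$ in an auxiliary point $q\in\C^3$. The space
\[
T=S_d\otimes H(1,j)
\]
has dimension $\binom{d+2}{2}h(1,j)$. An element $F\in T$ assigns to each flag a form $F(q;p,\ell)$ of degree $d$ in $q$, subject to the condition
\begin{equation}\label{eq:F}
F(q;p,\ell)=F_\ell(q;p)=F_p(q;\ell).
\end{equation}
Here $F_\ell(q;x)$ is a polynomial of bidegree $(d,1)$ on $\C^3\times\ell^\perp$, and $F_p(q;\lambda)$ is a polynomial of bidegree $(d,j)$ on $\C^3\times p^\perp$. Both are determined by $F$ and depend linearly on it.

We take $F$ apart in three steps, one for each term on the right-hand side of Theorem A.

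\subsubsection{Evaluating at the point}

First we put the auxiliary point on the point of the flag:
\[
\alpha(F)(p,\ell)=F(p;p,\ell).
\]
Along a line $\ell$ this function is given by the form $F_\ell(x;x)$, of degree $d+1$ in $x$. At a point $p$ it is given by the form $F_p(p;\lambda)$, of degree $j$ in $\lambda$. So we have a linear map $\alpha:T\to H(d+1,j)$.

\subsubsection{Differentiating along the line}

Suppose that $\alpha(F)=0$. For each line $\ell$, the binary form $F_\ell(x;x)$ has at least $k>d+1$ non-proportional zeros, so it vanishes identically.

For $q,x\in\ell^\perp$, the vector product $q\times x$ is a multiple of $\ell$. We write $q\times x=[q,x]\,\ell$. In suitable coordinates on $\ell^\perp$ we have $[q,x]=q_1x_2-q_2x_1$. On $\ell^\perp\times\ell^\perp$ write $F_\ell(q;x)=x_1A(q)+x_2B(q)$. Then $q_1A+q_2B=0$, and therefore
\begin{equation}\label{eq:G}
F_\ell(q;x)=[q,x]\,G_\ell(q)\qquad\text{for }q,x\in\ell^\perp,
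\end{equation}
with a unique form $G_\ell$ of degree $d-1$ on $\ell^\perp$. We define
\[
\beta(F)(p,\ell)=G_\ell(p).
\]

This function has degree $d-1$ along each line. We must show that it has degree $j+1$ at each point $p$. The map $v\mapsto v\times p$ sends $\C^3$ onto $p^\perp$, so there is a linear map $u:p^\perp\to\C^3$ with $u(\lambda)\times p=\lambda$. For a flag $(p,\ell)$ we then have $u(\ell)\in\ell^\perp$ and $[u(\ell),p]=1$. By (\ref{eq:F}) and (\ref{eq:G}),
\[
F_p\big(p+\tau u(\ell);\ell\big)=F_\ell\big(p+\tau u(\ell);p\big)=\tau\,G_\ell\big(p+\tau u(\ell)\big).
\]
Hence $G_\ell(p)$ is the value at $\lambda=\ell$ of
\[
\frac{d}{d\tau}\Big|_{\tau=0}F_p\big(p+\tau u(\lambda);\lambda\big)=\sum_{a=1}^3u_a(\lambda)\,\frac{\partial F_p}{\partial q_a}(p;\lambda).
\]
This is a form of degree $j+1$ in $\lambda$, and it does not depend on $\ell$. So we have a linear map $\beta:\ker\alpha\to H(d-1,j+1)$.

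\subsubsection{Dividing by the line}

Suppose that also $\beta(F)=0$. Each $G_\ell$ then has at least $k>d-1$ non-proportional zeros, so it vanishes identically. By (\ref{eq:G}), $F_\ell(q;x)=0$ whenever $q\in\ell^\perp$. Thus
\[
F_\ell(q;x)=\langle\ell,q\rangle\,F'_\ell(q;x),
\]
where $F'_\ell$ has bidegree $(d-1,1)$.

We claim that each $F_p$ factors in the same way. Consider the ternary form $F_p(q;q\times p)$, which has degree $d+j$ in $q$. If $(p,\ell)$ is a flag and $q\in\ell^\perp$, then
\[
F_p(q;q\times p)=[q,p]^j\,F_p(q;\ell)=[q,p]^j\,F_\ell(q;p)=0 .
\]
So this form vanishes on at least $r>d+j$ distinct lines, and it is identically zero.

Now let $\lambda\in p^\perp$ and $\langle\lambda,q\rangle=0$. If $q\notin\C p$, then $\lambda$ is a multiple of $q\times p$, and we conclude that $F_p(q;\lambda)=0$. By continuity this also holds for $q\in\C p$. In suitable coordinates on $\C^3\times p^\perp$ we have $\langle\lambda,q\rangle=\lambda_1q_1+\lambda_2q_2$, which is irreducible. Since $F_p$ vanishes on its zero set,
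\[
F_p(q;\lambda)=\langle\lambda,q\rangle\,F'_p(q;\lambda),
\]
where $F'_p$ has bidegree $(d-1,j-1)$. For $j=0$ this means that $F_p=0$.

We may now divide (\ref{eq:F}) by $\langle\ell,q\rangle$. The result is an element
\[
F'(q;p,\ell)=F'_\ell(q;p)=F'_p(q;\ell)
\]
of $S_{d-1}\otimes H(1,j-1)$, and the linear map $F\mapsto F'$ is injective on $\ker\beta$. Since
\[
\dim T=\operatorname{rank}\alpha+\operatorname{rank}\beta+\dim\ker\beta,
\]
Theorem A follows.\qed

\subsection{Proof of Theorem B}

We first normalise and then compute a trace, as in the design matrix method of \cite{BDWY,DSW,DGOS}. The idea of applying that method to polynomials whose degree is comparable to the number of points on a line is due to Dvir and Gopi \cite{DG}.

\subsubsection{A balanced subspace}

We may assume that $H(i,j)\neq0$. For a non-zero subspace $W\subseteq H(i,j)$ put
\[
s_p(W)=\dim\{f_p:f\in W\},\qquad\kappa(W)=\frac{\sum_ps_p(W)}{\dim W}.
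\]
The ratio $\kappa(W)$ is positive and takes finitely many values. Among the subspaces that minimise it, choose one of smallest dimension. Call it $W$, and write $s_p$ and $\kappa$ for its invariants. Since a space of binary forms of degree $j$ has dimension at most $j+1$, comparison with the whole space gives
\begin{equation}\label{eq:kappa}
\kappa\leq\frac{(j+1)\,n}{h(i,j)}.
\end{equation}

Let $E=W^*$. Each flag gives a vector $e_{p\ell}\in E$, namely evaluation at $(p,\ell)$. Let $U_p$ be the span of the vectors $e_{p\ell}$ at the point $p$. It has dimension $s_p$. More generally, if $E'\subseteq E$ is the annihilator of $W'\subseteq W$, then
\[
\dim\big((U_p+E')/E'\big)=s_p(W')\qquad\text{and}\qquad\dim(E/E')=\dim W'.
\]
By the choice of $W$, every proper non-zero subspace $W'$ has $\kappa(W')>\kappa$. So Lemma~\ref{lem:balance} provides a Hermitian product $(\,\cdot\mid\cdot\,)$ on $E$ with $\sum_p\Pi_p=\kappa\cdot\mathrm{id}$. Taking the trace of the square, we obtain
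\begin{equation}\label{eq:trace}
\kappa\sum_ps_p=\sum_ps_p+\sum_{p\neq p'}\tr(\Pi_p\Pi_{p'}).
\end{equation}

\subsubsection{Counting active flags}

Call a flag \emph{active} if $e_{p\ell}\neq0$. We use the following observation twice. Take a space of binary forms of degree $c-1$ that has dimension $t\geq1$, and take $\nu\geq c$ non-proportional vectors. At most $c-t$ of the vectors are common zeros of the space. So the number of the others is at least
\[
\nu-c+t=\frac{\nu t}{c}+(\nu-c)\Big(1-\frac tc\Big)\ \geq\ \frac{\nu t}{c}.
\]

First we apply this at a point $p$. It shows that $p$ has at least $rs_p/(j+1)$ active flags. If $N_\ell$ is the number of active flags on $\ell$, then
\begin{equation}\label{eq:active}
\sum_\ell N_\ell\ \geq\ \frac{r}{j+1}\sum_ps_p .
\end{equation}

Next consider a line $\ell$ with $N_\ell>0$, and let $t$ be the dimension of the span of its vectors $e_{p\ell}$. This is also the dimension of $\{f_\ell:f\in W\}$, so the observation gives $N_\ell/t\geq k/(i+1)$. Rescale the non-zero vectors $e_{p\ell}$ to unit vectors $v_p\in U_p$. Their Gram matrix has trace $N_\ell$ and rank $t$. By the Cauchy--Schwarz inequality for its eigenvalues,
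\[
\sum_{p\neq p'}|(v_p\mid v_{p'})|^2\ \geq\ \frac{N_\ell^2}{t}-N_\ell\ \geq\ \Big(\frac{k}{i+1}-1\Big)N_\ell .
\]

The number $\tr(\Pi_p\Pi_{p'})$ is the sum of $|(v\mid v')|^2$ over orthonormal bases of $U_p$ and $U_{p'}$. So it is never negative, and for the pairs above it is at least $|(v_p\mid v_{p'})|^2$. Two distinct points lie on at most one line. We can therefore sum over all lines and use (\ref{eq:active}):
\[
\sum_{p\neq p'}\tr(\Pi_p\Pi_{p'})\ \geq\ \Big(\frac{k}{i+1}-1\Big)\frac{r}{j+1}\sum_ps_p .
\]
Now (\ref{eq:trace}) gives $\kappa\geq1+\frac{r}{j+1}\big(\frac{k}{i+1}-1\big)$. Together with (\ref{eq:kappa}), this is Theorem~B.\qed

\subsection{Closely related topics}

\subsubsection{Pieri's rule}

Suppose that we use all points, lines and flags of the plane. Then $H(i,j)$ is an irreducible representation of $SL_3(\C)$, of dimension $(i+1)(j+1)(i+j+2)/2$. Theorem A becomes an equality, and it expresses Pieri's rule for the tensor product with $S_d$ (see \cite{FH}). Filtering a tensor product by the order of vanishing along a diagonal is a standard device in that setting. Our proof shows that a finite set of flags supports the same filtration, as long as the degrees stay below the numbers of incidences.

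For a finite system, $H(i,j)$ can be viewed as the space of sections of a line bundle on a nodal curve. The curve has one rational component for each point and each line, and one node for each flag. For $(n_3)$ configurations it is a graph curve in the sense of Bayer and Eisenbud \cite{BE}.

\subsubsection{Arbitrary arrangements}

The usual pruning argument removes the assumption on the individual elements.

\begin{corollary}
Let $n$ points and $n$ lines in $\mathbb{CP}^2$ have $I\geq12n$ incidences. Then some subarrangement has at least $I/2$ incidences and at most $9216\,n^4/I^3$ degrees of freedom.
\end{corollary}

\begin{proof}
Put $k=\lceil I/(4n)\rceil\geq3$, and repeatedly delete elements with fewer than $k$ incidences. There are at most $2n$ deletions, and each destroys fewer than $I/(4n)$ incidences. What remains is a $[k,k]$-system, to which Theorem C applies.
\end{proof}

The subarrangement has at least eight degrees of freedom, so $I<11\,n^{4/3}$. This is the complex Szemer\'edi--Trotter theorem, which we have not used anywhere. For $I\geq\delta n^{4/3}$ the corollary gives $O(\delta^{-3})$ degrees of freedom. This makes the balanced case of \cite{CSY} explicit, and it allows $\delta$ to tend to zero with $n$.

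\subsubsection{Spatial configurations}

How large a space can a configuration span? This is the question of its \emph{dimension}, studied in \cite{Gr,Ge}.

\begin{corollary}\label{cor:span}
Let $r\geq k\geq3$, and let $n$ points span a real or complex projective space of dimension $D$. Suppose that each of the points lies on at least $r$ lines that contain at least $k$ of the points. Then $D+1\leq40\,n/(rk^2)$.
\end{corollary}

\begin{proof}
Choose coordinate vectors $\hat p\in\C^{D+1}$. A generic linear map $\pi:\C^{D+1}\to\C^3$ keeps the points distinct and sends the lines to distinct lines. So it produces an $[r,k]$-system with points $p=\pi(\hat p)$. Let $\xi$ be a linear form on $\C^{D+1}$. Since $\pi$ is injective on the two-dimensional subspace of each line, the function $f(p,\ell)=\xi(\hat p)$ lies in $H(1,0)$. The vectors $\hat p$ span $\C^{D+1}$, so $f$ determines $\xi$. Hence $D+1\leq h(1,0)$, and Theorem C applies.
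\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Hinged grids}\label{sec:grids}

We now show that Theorem C has the right order for all $r\geq k\geq3$. Our building block is a variant of a grid of Elekes \cite{El}. Write $L(a,b)$ for the line $y=ax+b$. For an integer $N\geq2rk$, a \emph{grid} consists of
\[
\begin{array}{lll}
\text{the points }(x,y)&\text{with }1\leq|x|\leq k,&0\leq y<N,\\[1mm]
\text{the lines }L(a,b)&\text{with }1\leq|a|\leq r,&0\leq b<N,
\end{array}
\]
where all coordinates are integers. We call $y$ and $b$ the \emph{heights}. We also allow a grid to contain any selection of the corresponding elements of height $N$.

\begin{lemma}\label{lem:grid}
A grid, with all its incidences, is a connected $[r,k]$-system.
\end{lemma}

\begin{proof}
Take an element of height $\eta\leq N$. We look for an incident element whose first coordinate has a given absolute value. This fixes $g=|ax|$, with $1\leq g\leq rk$. By choosing the sign of that coordinate, we can give the partner the height $\eta-g$ or the height $\eta+g$. The first lies in $[0,N)$ if $\eta\geq g$, and the second does otherwise. So each point lies on at least $r$ lines, and each line contains at least $k$ points.

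In particular, every element is incident with an element of height below $N$ whose first coordinate is $\pm1$. Such elements form four paths
\[
\ldots,\ (1,\eta),\ L(1,\eta-1),\ (-1,\eta-2),\ L(-1,\eta-3),\ (1,\eta-4),\ \ldots,
\]
one for each residue of $\eta$ modulo $4$. These are joined to each other by the paths
\[
(1,\eta),\ L(2,\eta-2),\ (2,\eta+2),\ L(1,\eta),\ (1,\eta+1)\qquad(\eta=2,3,4).\qedhere
\]
\end{proof}

Two grids can share many incidences and still move against each other. Consider the affine map
\[
T_\theta(x,y)=(x+\theta,\ y+\theta x+\theta^2).
\]
It sends $L(a,b)$ to $L(a+\theta,\,b-a\theta)$. For every $\theta$, this image passes through the point $(a,a^2+b)$. So as $\theta$ varies, each line turns about a pivot of its own.

\begin{construction}\label{con:hinge}
Take grids $\mathcal G_1,\ldots,\mathcal G_t$ and algebraically independent real numbers $\theta_1,\ldots,\theta_{t-1}$. Form the union
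\[
\mathcal G_1\ \cup\ T_{\theta_1}(\mathcal G_2)\ \cup\ T_{\theta_1}T_{\theta_2}(\mathcal G_3)\ \cup\ \cdots\ \cup\ T_{\theta_1}\cdots T_{\theta_{t-1}}(\mathcal G_t),
\]
and take all its incidences as flags.
\end{construction}

\begin{theorem}\label{thm:hinge}
Construction~\ref{con:hinge} gives a connected real $[r,k]$-system with at least $t+7$ degrees of freedom.
\end{theorem}

\begin{proof}
In the $i$-th piece, all abscissas and all slopes are congruent to $\theta_1+\cdots+\theta_{i-1}$ modulo $\mathbb Z$. So the pieces have no element in common. If $|a|\leq k$ and $b<k^2$, the pivot $(a,a^2+b)$ belongs to every grid. The copy of $L(a,b)$ in each piece after the first therefore passes through a point of the preceding piece. This gives at least $2k^3$ incidences between consecutive pieces, and the union is connected by Lemma~\ref{lem:grid}.

Each incidence is a polynomial equation in the $\theta_i$ with integer coefficients. By algebraic independence, it holds for all values of the parameters. We can thus vary the $\theta_i$ slightly and apply a projective transformation. The resulting realisation determines the transformation, through its first piece, and then it determines the $\theta_i$. So we have an injective semialgebraic family of real realisations with $8+(t-1)$ parameters.
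\end{proof}

With $N=2rk$ each grid has $4rk^2$ points, so the first bound of Theorem C is sharp up to its constant. Now let $r=k$. Using the optional elements of height $N$, we obtain grids with $n'$ points and $n'$ lines for every $n'\geq4k^3$. Any $n\geq4k^3$ is a sum of $t=\lfloor n/(4k^3)\rfloor$ such numbers. Theorem~\ref{thm:hinge} then proves part (ii) of the Main Theorem.

Corollary~\ref{cor:span} is sharp in the same sense. Place the grids one after another in a large projective space. Let the plane of each new grid meet the span of the earlier ones in a single point. Choose this to be a point of the new grid that lies on an earlier line and differs from all earlier points. Then $t$ grids form a connected system that spans dimension $2t$.

\subsection{Exactly $k$ flags per element}\label{sec:exact}

The order $n/k^3$ also occurs when the flags form a connected combinatorial $(n_k)$ configuration. We use a theorem of Chakraborti, Janzer, Methuku and Montgomery \cite{CJMM}: there is a constant $c>0$ such that every graph with all degrees between $K$ and $2K$ contains a regular subgraph of degree at least $cK$.

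Apply this to the incidence graph of the smallest grid whose two parameters equal $K=\max(k,\lceil k/c\rceil)$. A regular bipartite graph is a union of perfect matchings, so we find a connected $k$-regular subgraph. It is a system with $O(k^3)$ points and exactly $k$ flags at each element.

Choose one of its flags $(p,\ell)$. Place $t\geq3$ projective copies of the system so that the copies $\ell_i$ of $\ell$ are the sides of a generic $t$-gon, and the copies of $p$ are its vertices $p_i=\ell_i\cap\ell_{i+1}$. Replace each flag $(p_i,\ell_i)$ by $(p_i,\ell_{i+1})$. The graph of flags stays $k$-regular. It is connected, since a regular bipartite graph of degree at least two has no bridge. Each copy can still be moved by the five-dimensional stabiliser of $(p_i,\ell_i)$, and generic choices keep all elements distinct. This gives at least $5t$ degrees of freedom on $O(tk^3)$ points.

\subsection{Flexible lines}

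The incidence calculus of Berman, G\'evay and Pisanski \cite{BGP} makes use of configurations with a \emph{flexible line}, whose $k$ points can be put in arbitrarily prescribed positions. Such configurations are useful because they can be glued to any other one. Their realisation space has dimension at least $k$, so the Main Theorem gives
\[
n\ \geq\ k^4/144 .
\]
This exceeds the Szemer\'edi--Trotter bound by a factor of order $k$.

\subsection{Back to Gr\"unbaum and Poncelet}

For small $k$ it is better to use Theorem B directly. With $i=j=1$ and $r=k=4$, it shows that an $(n_4)$ configuration has at most $2n/3$ degrees of freedom, where \cite{DGOS} gives $4n/5$. On the other side, disjoint copies of the Gr\"unbaum--Rigby configuration, each moving by Poncelet's Porism as in \cite{BGRT}, have at least $10n/21$. So the supremum of the number of degrees of freedom per point, over all $(n_4)$ configurations, lies between $10/21$ and $14/21$. We do not know its exact value.

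\appendix
\section{Proof of the balancing lemma}\label{app}

We prove Lemma~\ref{lem:balance} by the usual variational argument. Identify $E$ with $\C^N$ and discard those $U_p$ that are zero. Let $A_p$ be a matrix whose columns form a basis of $U_p$. On the $N\times N$ matrices $M$ with $|\det M|=1$, consider
\[
\Phi(M)=\sum_p\log\det(A_p^*M^*MA_p).
\]

\subsection{The minimum is attained}

Take a sequence of matrices along which $\Phi$ tends to its infimum. Multiplying $M$ on the left by a unitary matrix does not change $\Phi$. By the singular value decomposition, we may assume that the members of the sequence have the form
\[
M=\operatorname{diag}(e^{t_1},\ldots,e^{t_N})\,Q,\qquad t_1\geq\cdots\geq t_N,\qquad\sum_at_a=0,
\]
with $Q$ unitary. After passing to a subsequence, $Q$ tends to a unitary matrix $Q_\infty$.

For each $p$, go through the rows of $Q_\infty A_p$ from the top, and select each row that is independent of the earlier ones. Let $J_p$ be the set of selected indices, and put
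\[
c_a=\sum_p|J_p\cap\{1,\ldots,a\}|.
\]
Let $E_a$ be the common kernel of the first $a$ rows of $Q_\infty$. It has codimension $a$. The number $|J_p\cap\{1,\ldots,a\}|$ is the rank of the first $a$ rows of $Q_\infty A_p$, which equals $\dim((U_p+E_a)/E_a)$. So the hypothesis of the lemma gives $c_a>\kappa a$ for $0<a<N$. Also, $c_0=0$ and $c_N=\kappa N$.

By the Cauchy--Binet formula, $\det(A_p^*M^*MA_p)$ is the sum of the squared absolute values of the maximal minors of $MA_p$. We keep only the minor with rows $J_p$. The corresponding minor of $QA_p$ has a non-zero limit. So there is a constant $C$ such that, far enough along the sequence,
\[
\Phi(M)+C\ \geq\ 2\sum_p\sum_{a\in J_p}t_a\ =\ 2\sum_{a=1}^{N-1}(c_a-\kappa a)(t_a-t_{a+1}).
\]
The equality is summation by parts, using $\sum_at_a=0$. The left-hand side is bounded above, and all coefficients $c_a-\kappa a$ are positive. Hence the non-negative differences $t_a-t_{a+1}$ are bounded, and so are the $t_a$. A subsequence therefore converges to a minimiser $M_0$.

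\subsection{The minimum is balanced}

We change coordinates by $M_0$, so that the minimum is attained at the identity. For the standard inner product in these coordinates we have $\Pi_p=A_p(A_p^*A_p)^{-1}A_p^*$. Every Hermitian matrix $X$ of trace zero satisfies
\[
0=\frac{d}{d\tau}\Big|_{\tau=0}\Phi(e^{\tau X})=2\sum_p\tr\big((A_p^*A_p)^{-1}A_p^*XA_p\big)=2\tr\Big(X\sum_p\Pi_p\Big).
\]
So the Hermitian matrix $\sum_p\Pi_p$ is a multiple of the identity. Its trace is $\sum_p\dim U_p=\kappa N$, and thus it equals $\kappa\cdot\mathrm{id}$.\qed

\end{document}
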